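\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sh}{\mathbb S}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cY}{\mathcal Y}
\newcommand{\MM}{\overline{\mathcal M}}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fI}{\mathfrak I}
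\newcommand{\fN}{\mathfrak N}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\one}{\mathbf 1}
\newcommand{\by}{\mathbf y}
\newcommand{\FT}{\mathsf F}
\newcommand{\DD}{\mathsf D}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\spf}{Spf}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\fg}{ft}
\DeclareMathOperator{\grad}{grad}

\begin{document}
\title{A Peterson presentation of quantum cohomology of flag bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a principal bundle with simple structure group $G$ over a smooth projective variety. We construct one formal scheme, lying over the Peterson scheme of $G^\vee$, whose Bruhat strata are the spectra of the localized quantum cohomology rings of all the flag bundles $E/P$. A partial compactification of each stratum gives the ring before localization. All curve classes are counted, and no splitting or positivity is assumed. Peterson's presentation of the equivariant quantum cohomology of $G/P$, proved by Chow, is the part that counts curves in the fibers.
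\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main results}
Let $G$ be a simple complex algebraic group of rank $r$ and of any isogeny type, and let $P$ be a standard parabolic subgroup with Levi factor $L$. Peterson's presentation, proved by Chow \cite{Ch}, identifies the equivariant quantum cohomology of $G/P$ with the coordinate ring of a stratum of a scheme that does not depend on $P$. For a principal $G$-bundle $E$ on a smooth projective variety $X$, this describes the contribution of curves in the fibers of $\pi:E/P\to X$ to the quantum product of $E/P$. We extend the presentation to the whole product, for every $X$ and every $E$.

Write $H(-)$ for even cohomology with complex coefficients. Let $Q$ be the Novikov variable of $X$ and $\tau$ the formal point of $H(X)$. A curve in $E/P$ has a class $(\beta,d)\in H_2(X;\ZZ)\times\pi_1(L)$. Put $K:=\CC[\pi_1(L)]$, and let $\Lambda_P\subset K[[Q,\tau]]$ be the ring of series whose monomials $Q^\beta q^d$ are all effective. Denote by $QH(E/P)$ the module $H(E/P)\otimes\Lambda_P$ with the quantum product at $\pi^*\tau$. At $\tau=0$ this is the small quantum cohomology. Denote by $QH(E/P)_{loc}$ its extension to $K[[Q,\tau]]$.

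Fix homogeneous generators $c_1,\dots,c_r$ of $H_G(\mathrm{pt})$. The characteristic classes of $E$ are $\kappa_j:=c_j(E)\in H^{\geqslant4}(X)$ and the degree $\deg_E:H_2(X;\ZZ)\to\pi_1(G)$. Let $Z$ be the center of $G^\vee$, let $(\zeta,t_1,\dots,t_r)$ be the coordinates of $Z\times\mathbb A^r$, and put
\[ A:=\OO(Z\times\mathbb A^r),\qquad \cA:=H(X)\otimes A[[Q,\tau]],\qquad t\kappa:=\textstyle\sum_jt_j\kappa_j .\]

\begin{maintheorem}\label{A}
There is a series $\theta_E=\tau+t\kappa+O(Q)\in\cA$, independent of $P$, such that for every $P$ there is an isomorphism of $K[[Q,\tau]]$-algebras
\[ \Phi:\OO(\cY_P^*(\theta_E))\xrightarrow{\sim}QH(E/P)_{loc} \]
which restricts to an isomorphism of $\Lambda_P$-algebras
\[ \OO(\cY_P(\theta_E))\xrightarrow{\sim}QH(E/P).\]
Moreover:
\begin{enumerate}
\item $\Phi(\partial_\gamma\theta_E)=\pi^*\gamma$, where $\partial_\gamma$ is the $\tau$-derivative along $\gamma\in H(X)$.
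\item The function on $\cY_P$ that corresponds to $a\in H_G(G/P)$ in Peterson's presentation is sent to $a+O(Q)$, and exactly to $a$ if $a$ has degree two.
\item $\theta_E$ is determined recursively by $\kappa_1,\dots,\kappa_r$, $\deg_E$ and the genus-zero Gromov--Witten invariants of $X$.
\end{enumerate}
\end{maintheorem}

We now define the schemes. Put $\fc:=\spec\CC[c]$, and let $x:\fc\to e+\mathfrak b_-^\vee$ be a Kostant section. Let $C_P:=U_-^\vee w_Pw_0B_-^\vee/B_-^\vee$. The Peterson stratum and the universal centralizer are
\begin{align*}
\cY_P&:=\Big\{(gB_-^\vee,c)\in C_P\times\fc\ \Big|\ g^{-1}\cdot x(c)\in\mathfrak b_-^\vee\oplus\textstyle\bigoplus_{i=1}^r\mathfrak g^\vee_{\alpha_i^\vee}\Big\},\\
J&:=\{(g,c)\in G^\vee\times\fc\mid g\cdot x(c)=x(c)\}.
\end{align*}
The preimages $J_P\subset J$ of the cells $C_P$ stratify $J$. Each $J_P$ maps to $\cY_P$, and the torus part of the Bruhat decomposition of $g$ makes $\OO(J_P)$ a $K$-algebra (Proposition \ref{peterson}).

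Let $\fm$ be the ideal of series vanishing at $Q=\tau=0$, and let $\theta\in\cA$ satisfy $\theta\equiv t\kappa$ mod $\fm$. Equip $\cA$ with the big quantum product $\star_\theta$ of $X$ at $\theta$, in which $Q^\beta$ is replaced by $\zeta^{\deg_E\beta}Q^\beta$. Put $\cY^*(\theta):=\spf(\cA,\star_\theta)$. The Toda flow
\begin{equation}\label{toda}
g=\zeta\exp\Big(\sum_jt_j\,(\grad c_j)(x(c))\Big),
\end{equation}
evaluated at $c_j=\partial\theta/\partial t_j$, defines a morphism $\cY^*(\theta)\to J$. The strata of $\cY^*(\theta)$ are
\[ \cY_P^*(\theta):=\cY^*(\theta)\times_JJ_P .\]
Finally, $\cY_P(\theta)$ is the closure of the image of $\cY_P^*(\theta)$ in $\cY_P\times H(X)^*\times\spec\Lambda_P$. That is, $\OO(\cY_P(\theta))$ is the $\Lambda_P$-subalgebra of $\OO(\cY_P^*(\theta))$ generated by the image of $\OO(\cY_P)$ and the functions $\partial_\gamma\theta$.

Thus the small quantum cohomology rings of all the flag bundles of $E$ are cut out of a single $r$-parameter family of big quantum cohomology rings of $X$. The stratum of $B$ is open, and the stratum of $G$ is $\{t=0\}$. The coefficients of $\theta_E$ come from integrals over the loci of rational curves in $X$ along which $E$ jumps; see \eqref{fE}.

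For a fixed $P$, the other choices of $\theta$ give the big quantum cohomology. Here we allow $\theta$ to lie in $\cA_K:=H(X)\otimes(A\otimes K)[[Q,\tau]]$, we take the fiber product over $J\times\spec K$, and we may adjoin further formal variables to $\tau$.

\begin{maintheorem}\label{B}
For every $\theta\in\cA_K$ with $\theta\equiv t\kappa$ mod $\fm$, there are a bulk parameter $\sigma(\theta)\equiv0$ mod $\fm$ and an isomorphism of $K[[Q,\tau]]$-algebras
\[ \OO(\cY_P^*(\theta))\xrightarrow{\sim}\big(H(E/P)\otimes K[[Q,\tau]],\star_{\sigma(\theta)}\big)\]
induced by the differential of $\sigma$. Every bulk parameter that vanishes modulo $\fm$ occurs.
\end{maintheorem}

Chow's theorem is an input to the proofs. We work over $\CC$ and do not improve on its coefficient ring. The torus-equivariant form of our results is explained in Remark \ref{equiv}.

\subsection{History}
Peterson announced his presentation in 1997 \cite{Pe}. The case $P=B$ follows from work of Givental, Kim and Kostant \cite{GK,Kim,Ko3}, and type A is due to Rietsch \cite{Ri}. Chow \cite{Ch} proved the general case using theorems of Lam--Shimozono \cite{LS} and Yun--Zhu \cite{YZ}. The interpretation of equivariant quantum cohomology by curves in the fibers of a bundle goes back to \cite{AS,GK}. When $X$ is a point, Theorem \ref{B} is a counterpart of the big mirror theorem of Hinault, Li, Yu, Zhang and Zhang \cite{HLYZZ}.

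For curves that move in the base, the closest results are mirror theorems. Brown \cite{Br} treated split toric bundles and Oh \cite{Oh} split flag bundles of type A. Iritani and Koto \cite{IK} treated the projectivization of any vector bundle, and decomposed its quantum cohomology into copies of that of the base. Ciocan-Fontanine and Koto \cite{CK} proved a mirror theorem for the flag bundles of any vector bundle. These papers use a presentation of the fiber as a quotient of a vector space, and they treat one fiber at a time. We know of no earlier form of Theorem \ref{A}, even in type A.

Several ideas are borrowed. Teleman \cite{Te} proposed that symplectic reduction at a coadjoint orbit is mirror to intersection with a Lagrangian in $J_P$, and this suggests the shape of Theorem \ref{A}. Fourier transforms between Givental cones appear in \cite{Br,IK}. Shift operators are taken from \cite{Se,BMO,Ir}, and the functions $t_j$ are related to Savelyev's quantum characteristic classes \cite{Sa}. Other splitting principles in Gromov--Witten theory are found in \cite{LLQW,FL}. Section \ref{s5} adapts to nodal curves the use of principal bundles by Woodward \cite{Wo} and Chow \cite{Ch2}.

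\subsection{Example: a Hirzebruch surface}\label{example}
Let $G=\mathbf{PGL}_2$ and $P=B$. Write $2h$ for the positive root, $c=h^2$, and $p$ for half the first Chern class of the vertical tangent bundle. Then $K=\CC[q^{\pm1/2}]$, and on $J_B$ we have
\[ p^2=c+q,\qquad \zeta e^{\pm th}=q^{-1/2}(p\mp h).\]
Hence $\zeta\equiv q^{-1/2}p$ and $t\equiv-1/p$ modulo $c$.

Take $X=\PP^1$, with point class $y$, and $E/B=\PP(\OO\oplus\OO(1))$. Here $\kappa=0$ and $\deg_E\neq0$. We work at $\tau=0$ and modulo $Q^2$. Then (see Remark \ref{excomp})
\[ \theta_E=\zeta Q\Big(\frac t4+\frac{yt^2}{16}\Big),\qquad \tilde y:=\partial_y\theta_E=y+\theta_E .\]
Let $Q':=Qq^{-1/2}$ be the monomial of the exceptional curve. Since $y\star_\theta y=\zeta Q$, we find on $\cY_B^*(\theta_E)$ that
\[ \tilde y^2=\zeta Q\Big(1+\frac{yt}2\Big)=Q'\Big(p-\frac{\tilde y}2\Big),\qquad p^2-q=\frac{\partial\theta_E}{\partial t}=\frac{\tilde y^2}4 .\]
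These are the known relations of the quantum cohomology of this surface. The uncorrected series $\tau+t\kappa$ would give the false relation $p^2=q$.

\subsection{Organization}
Section \ref{s2} puts Chow's theorem in the form we need. Section \ref{s3} organizes the counts of parabolic reductions of bundles on nodal curves into a field theory. Section \ref{s4} constructs, for each $P$, a transform from Givental's cone of $X$ to a cone attached to $E/P$. Section \ref{s5} finds one point whose transforms lie over $\pi^*\tau$ for all $P$ at once, and this defines $\theta_E$. The main results are proved in Section \ref{s6}. Two auxiliary proofs are deferred to Appendix \ref{app}.

\section{Preliminaries}\label{s2}

\subsection{Notation}
We follow \cite{Ch} for the root datum. In particular $T\subset B$ is a maximal torus, $W$ is the Weyl group, and $\alpha_{k+1},\dots,\alpha_r$ are the simple roots of $L$. We write $h$ for a point of $\ft$, so that $H_T(\mathrm{pt})=\CC[h]$ and $\CC[c]=\CC[h]^W$. Each $c_j$ has degree at least two in $h$. For a cocharacter $\lambda$ of $T$, let $\partial_\lambda$ be the derivative along $\lambda$, and let $\zeta^\lambda\in A$ be the character of $Z$ defined by $\lambda$.

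Let $\OO(\lambda)$ be the principal bundle on $\PP^1$ induced from $\OO(1)$ by $\lambda$. Degrees of bundles are normalized by $\deg\OO(\lambda)=[\lambda]$. The class $d$ of a curve in $E/P$ is minus the degree of the induced $L$-bundle. The Schubert curves in a fiber then have the monomials $q_i=q^{[\alpha_i^\vee]}$, $1\leqslant i\leqslant k$.

Give $\tau$ order one, and give $Q^\beta$ the order $\int_\beta c_1(\OO_X(1))$ for a fixed ample line bundle. We write $\fm^N$ for the ideal of series of order at least $N$. Modules over $\CC[[Q,\tau]]$, including Laurent series in $z$, are completed for this filtration.

\subsection{The universal centralizer}
Identify $\ft$ with $\ft^\vee$ by $\alpha_i^\vee\mapsto|\alpha_i^\vee|^2\alpha_i$. This determines an invariant form on $\mathfrak g^\vee$ and extends each $c_j$ to an invariant polynomial, whose gradient appears in \eqref{toda}. Let $e$ be the principal nilpotent of \cite{Ch}, so that the element $e^T(h)$ there is $e+h$. We take $x(0)=e$. The following facts are due to Kostant \cite{Ko1,Ko2}.

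First, $x(c(h))$ is conjugate to $e+h$ by a morphism $\ft\to U_-^\vee$. Hence $\cY_P\times_\fc\ft$ is the stratum studied in \cite{Ch}, and $J\times_\fc\ft$ is the centralizer of $e+h$ in $B^\vee$. On the latter, each $\lambda$ defines a function $\lambda(g)$.

Second, $J$ is smooth over $\fc$, the gradients form a basis of its Lie algebra, and its fiber over $0$ is the product of $Z$ and a vector group. Hence \eqref{toda} identifies the $(c)$-adic completion of $\OO(J)$ with $A[[c]]$, and
\begin{equation}\label{char}
\lambda(g)=\zeta^\lambda\exp\Big(\sum_jt_j\,\partial_\lambda c_j\Big).
\end{equation}

\subsection{Peterson--Chow's theorem}
Let $s_\lambda\in H_T(G/P)\otimes K$ be the Seidel element of $\OO(\lambda)$. Its $q^d$-coefficient is the push-forward, under evaluation at $\infty$, of the virtual class of stable sections of $\OO(\lambda)/P$ of class $d$. These elements are multiplicative in $\lambda$ and satisfy $w(s_\lambda)=s_{w\lambda}$; see Lemma \ref{shift}.

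\begin{proposition}\label{peterson}
There is a representative $n_P$ of $w_Pw_0$ with the following properties. Writing $g\in U_-^\vee\,\bar q^{-1}n_P\,U_-^\vee$ defines a morphism $\bar q:J_P\to\spec K\subset T^\vee$, and there is an isomorphism of $K[c]$-algebras
\[ \Phi_0:\OO(J_P)\xrightarrow{\sim}QH_G(G/P)\otimes_{\CC[q]}K \]
such that:
\begin{enumerate}
\item $\Phi_0$ induces an isomorphism $\OO(\cY_P)\simeq QH_G(G/P)$;
\item after base change to $\ft$, it sends $\lambda(g)$ to $s_\lambda$;
\item $\OO(J)\otimes K\to\OO(J_P)$ is surjective;
\item for $P=B$, the map $A=\OO(J)/(c)\to\OO(J_B)/(c)$ is injective.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose $G$ is simply connected, and take Chow's representative. Over $\ft$, the isomorphism and (1) are \cite[Theorems A and B]{Ch}, with $g=b^{-1}$; the equations $\alpha_i^\vee(\bar q)=1$ for $i>k$ are obtained in \cite[Section 6.1]{Ch}. That isomorphism is induced by $\Phi_{PLS}\circ\Phi_{YZ}$, whose image generates the target over $K$. This gives (3). By \cite[Section 4.2]{Ch}, $\Phi_{YZ}$ sends $\lambda(b)$ to the class of the fixed point of the affine Grassmannian indexed by $\lambda$. By \cite[Sections 3.2 and 3.3]{Ch}, $\Phi_{PLS}$ sends this class to $s_{-\lambda}$. This gives (2).

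Over the generic point of $\ft$, the source is generated by $K$ and the $\lambda(g)$, and $w$ sends $\lambda(g)$ to $(w\lambda)(g)$. So the isomorphism is $W$-equivariant, and we take invariants.

For general $G$, lift the representative to $G^\vee$. Then $J_P$ is a $Z$-torsor over the scheme just considered, and $\bar q$ identifies it with the pull-back of $\spec K\to\spec\CC[q_i^{\pm1}]$. So $\Phi_0$ extends $K$-linearly. The ratio $s_\lambda/\Phi_0(\lambda(g))$ lies in $QH_T(G/P)[q_i^{-1}]$, is multiplicative in $\lambda$, and is trivial on coroots. It is therefore a $W$-invariant root of unity. Since $H_G(G/P)$ is a domain, so is $QH_G(G/P)$, and the ratio is a scalar. Thus it is a character of $\pi_1(G)$. We remove it by multiplying $n_P$ by an element of $Z$.

For (4), the fiber of $J_B$ over $0$ is a non-empty $Z$-stable open subset of $Z\times\mathbb A^r$.
\end{proof}

\section{Field theories over $BG$}\label{s3}

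\subsection{Definition}
A \emph{family} over a stack $S$ is a prestable genus-zero curve $\cC\to S$ with markings $x_1,\dots,x_n$ $(n\geqslant0)$ and a $G$-bundle $\cE$ on $\cC$. Families form a smooth Artin stack $\fB_n$. A class on $\fB_n$ means a compatible system of elements of $\prod_mH^{2m}(U;K)$, where $U$ runs over the open substacks of finite type.

A \emph{contraction} $C'\to C$ is a map of prestable genus-zero curves that has degree one over each component of $C$ and respects the markings of $C$. Let $\fg_m:S_m\to S$ be the space of contractions onto fibers of $\cC$ that have $m$ further markings and are stable as maps. It carries a family whose bundle is the pull-back of $\cE$. We have $S_1=\cC$ and $S_{m+1}=(S_m)_1$.

\begin{definition}
Let $\cH$ be a finite free $K[[c]]$-module with a perfect symmetric pairing $\eta$ and an element $\one$. Write $\eta^{-1}=\sum\phi_\mu\otimes\phi^\mu$. A \emph{theory} on $\cH$ is a system of classes $\Omega(a_1,\dots,a_n)$ on the stacks $\fB_n$, which is $K$-multilinear in $a_i\in\cH$, is compatible with permutations, and satisfies:
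\begin{itemize}
\item[(T1)] $\Omega(\dots,\varphi a_i,\dots)=\varphi(x_i^*\cE)\,\Omega(\dots,a_i,\dots)$ for $\varphi\in K[[c]]$;
\item[(T2)] $\Omega(\vec a,\vec b)=\sum\Omega(\vec a,\phi_\mu)\,\Omega(\vec b,\phi^\mu)$ for a family glued from two families along markings;
\item[(T3)] $\Omega(\vec a,\one)=\fg_1^*\Omega(\vec a)$ on $S_1$;
\item[(T4)] $\Omega(a,b)=\eta(a,b)$ for the constant family $(\PP^1,0,\infty)$ over $BG$.
\end{itemize}
\end{definition}

The restriction of $\Omega$ to $\MM_{0,n}\times BG$ is a genus-zero cohomological field theory (CohFT) with unit over $K[[c]]$. We denote it by $\omega$ and its product by $\bullet$. Put
\[ \cH_X:=\big(H(X)\otimes_{\CC[c]}\cH\big)[[Q,\tau]],\]
where $c_j$ acts on $H(X)$ by $\kappa_j$, and give it the pairing $\int_X\eta$. For $n\geqslant3$ or $\beta\neq0$, define the \emph{correlators}
\[ \big\langle(\gamma_1\otimes a_1)\psi^{m_1},\dots,(\gamma_n\otimes a_n)\psi^{m_n}\big\rangle_\beta:=\int_{[\MM_{0,n}(X,\beta)]^{vir}}\Omega(a_1,\dots,a_n)\prod_i\psi_i^{m_i}\ev_i^*\gamma_i .\]
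The unstable correlators are zero by convention.

\subsection{The theory of $G/P$}
Put $\cH_P:=H_G(G/P)\otimes_{\CC[c]}K[[c]]$. In this case $\cH_X=H(E/P)\otimes K[[Q,\tau]]$. Let $\nu:\fN_{n,d}\to\fB_n$ parametrize the $n$-pointed stable maps $C'\to\cE/P$ of class $d$ whose projection to $C$ is a contraction. The morphism $\nu$ is proper and of Deligne--Mumford type.

Such a stable map gives a $P$-bundle on $C'$. The resulting morphism from $\fN_{n,d}$ to the stack of prestable curves with a $P$-bundle is \'etale. Indeed, the fibers of a contraction are connected and have $H^1(\OO)=0$, so the contraction and the descent of the $G$-bundle deform uniquely with $C'$ and the $P$-bundle. Consequently $\fN_{n,d}$ is smooth over $\mathfrak M_{0,n}\times(BP)^n$, where $\mathfrak M_{0,n}$ is the stack of prestable curves and the maps $\ev_i$ to $BP$ are given by the markings. Using $H(BP)=H_G(G/P)$, put
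\[ \Omega^P(a_1,\dots,a_n):=\sum_dq^d\,\nu_*\prod_i\ev_i^*a_i .\]
Over a base of finite type the classes $d$ are bounded below. Since $G/P$ is Fano, the sum is finite in each cohomological degree.

\begin{proposition}\label{geom}
$\Omega^P$ is a theory. Its stable correlators without $\psi$-classes are the generating series in $q$ of the Gromov--Witten invariants of $E/P$. For $p\in H^2_G(G/P)$ we have $\fg_{1*}\Omega^P(\vec a,p)=\partial_p\Omega^P(\vec a)$, where $\partial_pq^d:=(\int_dp)\,q^d$.
\end{proposition}
\begin{proof}
We argue as in \cite{Be}. (T1) is the projection formula. The smoothing parameter of a node of $C$ pulls back to the product of the smoothing parameters of the nodes in the chain of $C'$ above it. So the preimage of a boundary divisor is a reduced divisor, normalized by $\coprod\fN_{n_1+1,d_1}\times_{BP}\fN_{n_2+1,d_2}$. As the evaluation maps are smooth, this gives (T2).

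Over $S_1$, the stack $\fN_{n+1,d}$ is the universal curve of $\fN_{n,d}$, and it maps birationally to $\fN_{n,d}\times_SS_1$ for $S=\fB_n$. This gives (T3) and the divisor equation. In (T4), the terms with $d\neq0$ vanish because evaluation at $0$ and $\infty$ is invariant under rotation of $\PP^1$.

Stabilizing the projection to $X$ gives
\[ \MM_{0,n}(E/P,(\beta,d))=\fN_{n,d}\times_{\fB_n}\MM_{0,n}(X,\beta).\]
The obstruction theory of $\MM_{0,n}(X,\beta)$ over $\fB_n$ is the cohomology, on the curve, of the relative tangent bundle of $X\to BG$. We have $E/P=X\times_{BG}BP$, and pull-back by a contraction does not change the cohomology of a vector bundle. So the obstruction theory of the left side over $\fN_{n,d}$ is the pull-back of the former one. The claim on correlators follows because virtual pull-back commutes with proper push-forward \cite{Ma}.
\end{proof}

\subsection{Givental's cone}
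Let $\Omega$ be a theory, and let $\{\chi_\alpha\}$, $\{\chi^\alpha\}$ be dual bases of $\cH_X$. Let $\fn$ be the ideal generated by $\fm$ and $H^{\geqslant4}(X)$. The \emph{cone} $\cL(\Omega)\subset\cH_X((z))$ consists of the points
\begin{equation}\label{cone}
z\one+\by(z)+\sum_{\beta,m,\alpha}\frac{Q^\beta}{m!}\Big\langle\frac{\chi_\alpha}{z-\psi},\by(-\psi)^{\otimes m}\Big\rangle_\beta\chi^\alpha,\qquad \by\in(\fn,z^2)\cH_X[[z]].
\end{equation}
For $\sigma\in\fn\cH_X$, the correlators define a product $\star_\sigma$ and an operator
\[ M_\sigma a:=a+\sum_{\beta,m,\alpha}\frac{Q^\beta}{m!}\Big\langle\frac{\chi_\alpha}{z-\psi},a,\sigma^{\otimes m}\Big\rangle_\beta\chi^\alpha .\]
These sums are finite modulo $\fm^N$, because an insertion from $H^{\geqslant4}(X)$ or divisible by $\psi^2$ has complex degree at least two and raises the dimension by only one. All constructions commute with extension of the coefficient ring. Auxiliary formal or nilpotent variables are added to $\fm$.

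\begin{lemma}[Givental \cite{G2,G3}]\label{giv}\
\begin{enumerate}
\item $z\partial_aM_\sigma=M_\sigma\circ(a\star_\sigma)$, where $\partial_a$ differentiates $\sigma$ along $a$. The adjoint of $M_\sigma(-z)$ is $M_\sigma(z)^{-1}$. The point \eqref{cone} with $\by=\sigma$ is $zM_\sigma\one$.
\item The points of $\cL(\Omega)$ are the elements $zM_\sigma v$ with $\sigma\in\fn\cH_X$ and $v\in\one+(\fn,z)\cH_X[[z]]$. The pair $(\sigma,v)$ is unique, and the tangent space at this point is $T_\sigma:=M_\sigma\cH_X[[z]]$.
\item Suppose $f=zM_\sigma v$ depends on formal variables $\xi$, and $D$ is a polynomial in the operators $z\partial_\xi$. Then $Df\in zT_\sigma$, and $e^{\epsilon D/z}f\in\cL(\Omega)$ for a formal variable $\epsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
(T2) gives the topological recursion relations, and (T3) and (T4) give the string and dilaton equations. So (1) and (2) hold for formal $\by$ by \cite{G2}. They extend to our $\by$: after $\by$ is scaled by a formal variable, all the identities are polynomial in that variable modulo $\fm^N$.

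By (1), $z\partial_\xi$ preserves $zT_\sigma$. Hence $f\mapsto Df/z$ is a vector field tangent to the cone, and its formal flow preserves the cone.
\end{proof}

We use two more instances of these definitions. The CohFT $\omega$ has a cone $\cL(\omega)$ and operators $M^\omega_\rho$, with $\fn=(c)$. The variety $X$, with Novikov variables $\zeta^{\deg_E\beta}Q^\beta$, has a cone $\cL_X\subset\cA((z))$ and operators $M^X_\theta$, and likewise over $\cA_K$.

\subsection{Shift operators}
Let $\PP^1_\lambda$ be the family $(\PP^1,0,\infty,\OO(\lambda))$ over $B(T\times\mathbb G_m)$ for which the tangent weight at $0$ is $z$, and the bundle has Chern roots $h+z\lambda$ at $0$ and $h$ at $\infty$. Put $\cH_T:=\cH\otimes_{K[[c]]}K[[h,z]]$. Define $\Sh_\lambda:\cH_T\to\cH_T$ by
\[ \eta(\Sh_\lambda a,b)=\Omega(a,b)|_{\PP^1_\lambda}\quad(a,b\in\cH),\qquad \Sh_\lambda\circ\varphi(h,z)=\varphi(h+z\lambda,z)\circ\Sh_\lambda .\]
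This is consistent by (T1). Write $(a,b):=\eta(a(z),b(-z))$.

\begin{lemma}\label{shift}\
\begin{enumerate}
\item $\Sh_\lambda\Sh_\mu=\Sh_{\lambda+\mu}$, $\Sh_0=\mathrm{id}$, and $w\Sh_\lambda w^{-1}=\Sh_{w\lambda}$ for $w\in W$.
\item Modulo $z$, the operator $\Sh_\lambda$ is $\bullet$-multiplication by an element, which is $s_\lambda$ for $\Omega^P$. If $\lambda$ is in the coroot lattice, then $\Sh_\lambda\equiv\mathrm{id}$ modulo $(h,z)$.
\item $(\Sh_\lambda a,b)(h)=(a,\Sh_\lambda b)(h+z\lambda)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The family $\PP^1_{\lambda+\mu}$ degenerates equivariantly to a chain of two lines carrying $\OO(\mu)$ and $\OO(\lambda)$, so (T2) gives the product rule. Then $\Sh_0$ is idempotent, and it is invertible by (T4). The element $w$ identifies the families $\PP^1_\lambda$ and $\PP^1_{w\lambda}$. This proves (1).

For (2), forget the rotation and degenerate the family so that the degree of the bundle is carried by a tail attached at $1\in\PP^1$. If $\lambda$ is in the coroot lattice and we also forget $T$, the bundle deforms to the trivial one. For (3), exchange $0$ and $\infty$.
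\end{proof}

\begin{lemma}\label{log}
There is a $K[[z]]$-linear action $u\mapsto\hat u$ of $A$ on $\cH[[z]]$ with the following properties.
\begin{enumerate}
\item $[\hat u,c_j]=z\,\widehat{\partial u/\partial t_j}$, and each $\hat u$ is a $\bullet$-multiplication modulo $z$. For $\Omega^P$ it is multiplication by $\Phi_0(u)$ modulo $z$.
\item The operators $\hat\zeta^\lambda$ are self-adjoint for $(-,-)$, and $(\hat t_ja,b)-(a,\hat t_jb)=z\partial_{c_j}(a,b)$.
\item Put $\ell_j(\lambda):=\big(c_j(h+z\lambda)-c_j(h)\big)/z$. For $a\in\cH[[z]]$,
\begin{equation}\label{taylor}
\Sh_\lambda a=\sum_{m\in\mathbb N^r}\frac{\ell(\lambda)^m}{m!}\,\hat\zeta^\lambda\,\hat t^{\,m}a .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Let $o:=|\pi_1(G)|$. By Lemma \ref{shift}(2), $\Sh_{o\lambda}$ is unipotent modulo each power of $(h,z)$. Put
\[ \nabla_\lambda:=o^{-1}\log\Sh_{o\lambda},\qquad\hat\zeta^\lambda:=\Sh_\lambda e^{-\nabla_\lambda}.\]
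These operators commute with each other. In a basis of $\cH$ we have $\nabla_\lambda=z\partial_\lambda+\Gamma_\lambda$, where the matrix $\Gamma_\lambda$ is linear in $\lambda$. The operator $\hat\zeta^\lambda$ is $K[[h,z]]$-linear, multiplicative in $\lambda$, and trivial for coroots. So it is $W$-invariant and acts on $\cH[[z]]$.

The matrix-valued one-form $\Gamma$ on $\ft$ is $W$-invariant. By Solomon's theorem \cite{So}, invariant one-forms are freely generated over $\CC[c]$ by the $dc_j$. Thus $\Gamma=\sum\Gamma_j(c,z)\,dc_j$. Put $\hat t_j:=z\partial_{c_j}+\Gamma_j$. Since $\ft\to\fc$ is generically \'etale, these operators commute with each other and with the $\hat\zeta^\lambda$.

Now (1) follows from Lemma \ref{shift}(2), \eqref{char} and Proposition \ref{peterson}(2). For (2), apply Lemma \ref{shift}(3) to $n\lambda$. In each degree both sides are polynomial in $n$ on residue classes modulo $o$, and we compare constant and linear terms. For (3), note that $\sum_m\ell(s\lambda)^m\hat t^{\,m}a/m!$ solves $\partial_sY=\nabla_\lambda Y$ with $Y(0)=a$. It converges because $\ell_j(\lambda)\in(h,z)$.
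\end{proof}

\subsection{Two operations}
Givental's action on CohFTs \cite{G1}, \cite[Section 2]{PPZ} extends to theories. For $\by\in(c,z^2)\cH[[z]]$, put
\[ \Omega^{\by}(\vec a):=\sum_{m\geqslant0}\frac1{m!}\fg_{m*}\Omega\big(\vec a,\by(-\psi)^{\otimes m}\big).\]
The $m$-th term has complex degree at least $m$, so the sum converges. We also allow terms in $\by$ with nilpotent coefficients.

Let $(\cH',\eta',\one')$ be a second module of the same kind. Let $R:\cH'[[z]]\to\cH[[z]]$ be a $K[[c,z]]$-linear isomorphism which preserves $(-,-)$ and satisfies $R\one'\equiv\one$ mod $(c,z)$. Define $R^*\Omega(\vec a)$ as the sum, over all prestable trees weighted by $1/|\mathrm{Aut}|$, of the boundary push-forwards of the following classes. A vertex carries $\Omega^{\by}$ with $\by=z(R\one'-\one)$. The $i$-th leg carries $R(-\psi_i)a_i$. An edge carries the bivector corresponding under $\eta$ to
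\[ V(\psi',\psi''):=\frac{1-R(-\psi')R(\psi'')^{-1}}{\psi'+\psi''}.\]

\begin{lemma}\label{ops}
Let $(\Omega',U)$ be either $(\Omega^\rho,M^\omega_\rho)$, with $\rho$ independent of $z$, or $(R^*\Omega,R)$. Then:
\begin{enumerate}
\item $\Omega'$ is a theory, and its operators are $U^{-1}\Sh_\lambda U$ and $U^{-1}\hat uU$;
\item $\cL(\omega)=U\cL(\omega')$ and $\cL(\Omega)=U|_{c=\kappa}\,\cL(\Omega')$;
\item in the first case, $(\Omega^\rho)^{\rho'}=\Omega^{\rho+\rho'}$ and $M^{\Omega}_{\rho+\sigma}=M^\omega_\rho M_\sigma^{\Omega^\rho}$.
\end{enumerate}
\end{lemma}

The proof is given in Appendix \ref{app}.

\section{The Fourier transform}\label{s4}

\subsection{A splitting principle}
\begin{proposition}\label{rigid}
Two theories on $\cH$ with the same CohFT and the same shift operators have the same correlators.
\end{proposition}
\begin{proof}
A virtual class is a rational combination of images of projective varieties. So it suffices to show that, for a family over a projective variety $S$, the two theories agree after pull-back to some alteration of $S$.

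By Lemma \ref{alter} and (T3), we may assume that the curve is stable and that the bundle has a $B$-reduction. Conjugation by a regular dominant cocharacter deforms a $B$-bundle over $\mathbb A^1$ to a $T$-bundle, so we may assume that it has a $T$-reduction. Every line bundle on the projective scheme $\cC$ is a ratio of two globally generated ones. Hence the $T$-bundle is pulled back from a product $Y$ of projective spaces, and the family is pulled back from some $\MM_{0,n}(Y,\delta)$.

This stack is smooth and proper, and the family on it is equivariant for a torus acting on $Y$ with a dense orbit. Its equivariant cohomology embeds in that of the fixed locus. Up to finite covers of the fixed components and of the torus, the family there is glued from pieces of two kinds. The first are stable curves with a bundle pulled back from the classifying stack of the torus. The second are lines with one or two special points, pulled back from some $\PP^1_\lambda$. The theories agree on both kinds, by hypothesis and (T3). We conclude by (T2).
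\end{proof}

\subsection{Straightening the shift operators}
Put $H_0:=\cH_P/(c)$. The action of the $\hat\zeta^\lambda$ modulo $(c,z)$ gives an orthogonal decomposition $H_0=\bigoplus_{\zeta\in Z}H_0^\zeta$. We write $\zeta^\lambda$ for these operators on $H_0$.

A direct sum $\omega^0=\bigoplus_\zeta\omega^\zeta$ of CohFTs over $K$ on the $H_0^\zeta$ defines a theory $\Omega^0$ on $H_0[[c]]$ as follows. On $H_0^\zeta$ it is $\zeta^{\deg\cE}$ times the pull-back of $\omega^\zeta$ by stabilization of the curve. For $n\leqslant2$ we use the three-point function, padded with units. We extend by (T1).

\begin{proposition}\label{straight}
There are such an $\omega^0$ and an invertible linear operator $\Pi$ from $\cH_P$ to $H_0$, with coefficients in $K((z))[[c]]$ and with $\Pi|_{c=0}=\mathrm{id}+O(z)$, such that
\[ \Pi\,\hat t_j=z\partial_{c_j}\Pi,\qquad\Pi\,\hat\zeta^\lambda=\zeta^\lambda\Pi,\qquad z\Pi\one\in\cL(\omega^0),\qquad\Pi|_{c=\kappa}\,\cL(\Omega^P)=\cL(\Omega^0).\]
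\end{proposition}
\begin{proof}
Use a basis containing $\one$. For a theory on $\cH_P$, put $e_j:=\hat t_j\one|_{z=0}$, so that $\Gamma_j\equiv e_j\bullet$ mod $z$.

\emph{Step 1. There is $\rho\in(c)\cH_P$ such that all $e_j$ vanish for $(\Omega^P)^\rho$.} Suppose that all $e_j$ lie in $(c)^{N-1}\cH_P$, where $N\geqslant1$. The coefficient of $z$ in $[\hat t_i,\hat t_j]=0$ gives $\partial_{c_i}e_j\equiv\partial_{c_j}e_i$ mod $(c)^{N-1}$. So there is $\rho_N$, homogeneous of degree $N$ in $c$, with $\partial_{c_j}\rho_N\equiv-e_j$ mod $(c)^N$. We have $M^\omega_{\rho_N}\equiv1+z^{-1}\rho_N\bullet$ mod $(c)^{2N}$. By Lemma \ref{ops}(1), translation by $\rho_N$ changes $e_j$ by $\partial_{c_j}\rho_N$ modulo $(c)^N$. Continue inductively and take $\rho=\sum\rho_N$.

\emph{Step 2. A flat frame.} For $(\Omega^P)^\rho$, the operators $z^{-1}\hat t_j$ form a flat connection without pole in $z$. Restriction to $c=0$ identifies its flat sections with $H_0[[z]]$, and this preserves the pairing by Lemma \ref{log}(2). The $\hat\zeta^\lambda$ act on $H_0[[z]]$ with self-adjoint eigenprojectors $p_\zeta(z)$. Put
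\[ R_1:=\sum_\zeta p_\zeta(z)p_\zeta(0),\qquad R_0:=R_1(R_1^\dagger R_1)^{-1/2},\]
where $\dagger$ is the adjoint for $(-,-)$. Then $R_0\equiv1$ mod $z$, and $R_0$ is an isometry with $p_\zeta(z)R_0=R_0p_\zeta(0)$. Let $R$ be $R_0$ followed by flat extension. By Lemma \ref{ops}, the theory $\Omega':=R^*((\Omega^P)^\rho)$ on $H_0[[c]]$ has $\hat t_j=z\partial_{c_j}$ and $\hat\zeta^\lambda=\zeta^\lambda$. Its shift operators are thus $\zeta^\lambda e^{z\partial_\lambda}$.

\emph{Step 3. The CohFT $\omega'$ is constant and splits.} Let $\varsigma\in H_0$ have nilpotent coordinates, and put $M:=M^{\omega'}_\varsigma=1+O(z^{-1})$. By Lemmas \ref{log} and \ref{ops} applied to $(\Omega')^\varsigma$, the operators $M^{-1}\zeta^\lambda M$ and $zM^{-1}\partial_{c_j}M$ have no pole in $z$. They have no positive powers of $z$ either. So the first equals $\zeta^\lambda$, and the second is a multiplication operator. The second kills $\one$, because $M\one=\one+\varsigma/z+O(z^{-2})$, and so it is zero.

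By Lemma \ref{giv}(1), the numbers $\int_{\MM_{0,n}}\omega'(\vec a)$ are therefore independent of $c$, and they vanish when two arguments lie in different $H_0^\zeta$. The same holds for the classes $\omega'(\vec a)$, since boundary strata span the homology of $\MM_{0,n}$.

Take $\omega^0:=\omega'$ and $\Pi:=R^{-1}(M^\omega_\rho)^{-1}$. Proposition \ref{rigid} gives $\cL(\Omega')=\cL(\Omega^0)$, and Lemma \ref{ops} gives the rest.
\end{proof}

\subsection{The transform}
For $f\in\cA_K((z))$ and $a\in\cH_P[[z]]$, write $e^{-t\kappa/z}f=\sum\gamma\otimes u$, where $\gamma\in H(X)$ and $u$ is a series with coefficients in $A\otimes K$. Put
\[ \FT_P(f,a):=\sum\gamma\otimes\hat ua\in\cH_X((z)),\qquad\FT_P(f):=\FT_P(f,\one).\]
Lemma \ref{log}(1) gives
\begin{equation}\label{rules}
\FT_P(f,\hat ua)=\FT_P(uf,a),\qquad\FT_P(f,c_ja)=\FT_P(z\partial_{t_j}f,a).
\end{equation}

\begin{proposition}\label{fourier}
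$\FT_P$ maps $\cL_X$ into $\cL(\Omega^P)$.
\end{proposition}
\begin{proof}
Put $I(c):=\Pi\one$. By Proposition \ref{straight} and Taylor's formula,
\begin{equation}\label{FPi}
\Pi|_{c=\kappa}\,\FT_P(f)=f(\zeta,z\partial_c)\,I(c)\big|_{c=0}.
\end{equation}
We must show that the right side lies in $\cL(\Omega^0)$. This cone is a product over $\zeta\in Z$, so we fix $\zeta$. From now on we regard $c$ as an auxiliary formal variable in the coefficient ring. Let $\xi=\sum\xi^\alpha\gamma_\alpha$ be a new formal point of $H(X)$.

We have $M^{\Omega^0}_{\xi\otimes\one+1\otimes\varsigma}=M_\xi^X\otimes M_\varsigma^{\omega^0}$ for formal $\varsigma\in H_0$. This follows from Lemma \ref{ops}(3) and (T3), since the two-point class of $(\Omega^0)^\varsigma$ is $\zeta^{\deg\cE}\eta$. Indeed, $\fg_{m*}$ kills every class pulled back from $\MM_{0,m+2}$ for degree reasons. As $zI\in\cL(\omega^0)$, Lemma \ref{giv}(2) shows that $zM_\xi^X(1)\otimes I(c)\in\cL(\Omega^0)$.

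Write $f=zM^X_\theta v$, with $\theta=\sum\theta^\alpha(t)\gamma_\alpha$ and $v=\sum v^\alpha(t,z)\gamma_\alpha$. Put
\[ D_\theta:=\sum\theta^\alpha(z\partial_c)\,z\partial_{\xi^\alpha},\qquad D_v:=\sum v^\alpha(z\partial_c,z)\,z\partial_{\xi^\alpha}.\]
These are $(\fm,z)$-adic limits of operators allowed in Lemma \ref{giv}(3). By Lemma \ref{giv}(1),
\[ D_v\,e^{\epsilon D_\theta/z}\big(zM_\xi^X(1)\otimes I(c)\big)\Big|_{\xi=c=0}=\big(zM^X_{\epsilon\theta}v\big)(\zeta,z\partial_c)\,I(c)\big|_{c=0}.\]
The right side is congruent to $z\one+O(z^2)$ modulo $\fn$. So it lies in $\cL(\Omega^0)$ for formal $\epsilon$, by Lemma \ref{giv}(2) and (3). Modulo $\fm^N$ it is polynomial in $\epsilon$, and so is the equation \eqref{cone} that it satisfies. We may therefore set $\epsilon=1$.
\end{proof}

\section{The Peterson scheme of a principal bundle}\label{s5}

\subsection{A class that serves every $P$}
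Let $\fI\to\fB_1$ be the bundle of $B$-reductions at the marked point. On $\fI$ we have the Chern roots $h$ and the cotangent class $\psi$. Let $\fI^\circ\subset\fI$ be the open substack where the curve is smooth.

By the Birkhoff decomposition, $\fI^\circ$ is the union of strata $\fI_\lambda$, one for each cocharacter $\lambda$. The only object of $\fI_\lambda$ is $(\PP^1,\infty,\OO(\lambda))$ with its standard reduction, and its automorphism group is an extension of $T\times\mathbb G_m$ by a unipotent group. So the cohomology of $\fI_\lambda$ is the polynomial ring in $h$ and $\psi$, and $\psi$ corresponds to $z$. The $T$-weights of the normal space are roots, so its Euler class is not zero.

Let $\Xi^\lambda$ be the class of the closure $\overline{\fI}_\lambda$ \emph{in $\fI$}. An open substack of finite type meets finitely many of these closures. The Gysin sequences of the stratification split by parity. Hence every class on $\fI^\circ$ is uniquely of the form $\sum_\lambda\Xi^\lambda\varphi_\lambda(h,\psi)$. The matrix of restrictions $\Xi^\lambda|_{\fI_\mu}$ is triangular for the closure order, with non-zero diagonal.

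Let $\ell_j$ be the integral of $c_j(\cE)$ over the curve. It restricts to $\ell_j(\lambda)$ on $\fI_\lambda$. Define $D_\lambda\in A[[h,z]]$ by the expansion
\begin{equation}\label{Dlambda}
\zeta^{\deg\cE}\exp\Big(\sum_jt_j\ell_j\Big)=\sum_\lambda\Xi^\lambda D_\lambda(h,\psi)\qquad\text{on }\fI^\circ .
\end{equation}
Restricting to $\fI_\mu$ and using \eqref{taylor}, we obtain
\begin{equation}\label{triang}
\Sh_\mu a=\sum_\lambda\Xi^\lambda|_{\fI_\mu}\,\hat D_\lambda a\qquad(a\in\cH_P),
\end{equation}
where the coefficients in $h$ are written to the left of the operators. Finally, define a class on $\fB_1$ with coefficients in $A[[z]]$ by
\[ \DD(z):=\mathrm{av}\Big(\sum_\lambda\Xi^\lambda D_\lambda(h,z)\Big).\]
Here $z$ is independent of $\psi$. The map $\mathrm{av}$ multiplies by $1/|W|$ times the Euler class of the relative tangent bundle and pushes forward to $\fB_1$, so it is a left inverse of pull-back. The class $\DD(z)$ does not involve $P$.

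\begin{proposition}\label{univ}
For every $P$ we have $\hat\DD(z)\one=\sum_\mu\Omega^P(\phi_\mu)\otimes\phi^\mu$.
\end{proposition}
\begin{proof}
Pull the right side back to $\fI$ and expand it in a Schubert basis of $H_T(G/P)$. The coefficient of $q^d$ times a basis element is the push-forward of the preimage of a $B$-stable Schubert variety under
\[ \fN_{1,d}\times_{\fB_1}\fI\longrightarrow\mathfrak M_{0,1}\times[B\backslash G/P].\]
This morphism is smooth. Hence the curve is smooth at the generic point of each component of the preimage. The image of such a component is an irreducible closed substack of $\fI$ that meets $\fI^\circ$, so it is some $\overline\fI_\lambda$. Its push-forward is a multiple of $\Xi^\lambda$, possibly zero.

The pulled-back class is therefore $\sum_\lambda\Xi^\lambda b_\lambda$ on the whole of $\fI$, for some $b_\lambda\in H_T(G/P)\otimes K$. By (T3), its restriction to $\fI_\mu$ is $\Sh_\mu\one$. Comparing with \eqref{triang} gives $b_\lambda=\hat D_\lambda\one$. Now apply $\mathrm{av}$.
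\end{proof}

\subsection{Construction of $\theta_E$}
Map $\MM_{0,1+m}(X,\beta)$ to $\fB_1$ by forgetting the last $m$ markings without stabilizing. Define $f_E\in\cA((z))$ by
\begin{equation}\label{fE}
f_E:=e^{t\kappa/z}\bigg(z+\tau+\sum_{\beta,m}\frac{Q^\beta}{m!}\ev_{1*}\Big(\frac{\DD(z)}{z-\psi_1}\prod_{i=2}^{m+1}\ev_i^*\tau\cap[\MM_{0,1+m}(X,\beta)]^{vir}\Big)\bigg).
\end{equation}
On the open locus of trivial bundles $\DD(z)=1$, so $f_E\equiv ze^{(\tau+t\kappa)/z}$ mod $Q$. By Proposition \ref{univ} and (T3), $\FT_P(f_E)$ is the point \eqref{cone} with $\by=\pi^*\tau$. That is,
\begin{equation}\label{allP}
\FT_P(f_E)=zM_{\pi^*\tau}\one\qquad\text{for every }P.
\end{equation}

\begin{proposition}\label{oncone}
The series $f_E$ lies on $\cL_X$. It is the only point $f\in\cL_X\subset\cA((z))$ such that $f\equiv ze^{t\kappa/z}$ mod $\fm$ and $\FT_B(f)=z\one+\pi^*\tau+O(z^{-1})$.
\end{proposition}
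\begin{proof}
The map $H(X)\otimes A\to H(X)\otimes_{\CC[c]}\cH_B$, $\gamma\otimes u\mapsto\gamma\otimes\Phi_0(u)$, is injective. To see this, filter by the degree of $\gamma$ and use Proposition \ref{peterson}(4). By Lemma \ref{log}(1), it follows that
\begin{equation}\label{order}
\delta\text{ and }\FT_B(e^{t\kappa/z}\delta)\text{ have the same order in }z,\qquad\delta\in H(X)\otimes A((z)).
\end{equation}

We prove by induction that $f_E$ lies on $\cL_X$ modulo $\fm^N$. The case $N=1$ is clear. Suppose that $f_E\equiv f^\circ$ mod $\fm^N$ with $f^\circ\in\cL_X$, and write $f_E-f^\circ\equiv e^{t\kappa/z}\delta$ mod $\fm^{N+1}$. Both $\FT_B(f_E)$ and $\FT_B(f^\circ)$ lie on $\cL(\Omega^B)$, by \eqref{allP} and Proposition \ref{fourier}. So their difference modulo $\fm^{N+1}$ is tangent to the cone at their common reduction $z\one$ modulo $\fm$. This means that it has no pole in $z$. By \eqref{order}, $\delta$ has no pole. Hence $e^{t\kappa/z}\delta$ is tangent to $\cL_X$ at $ze^{t\kappa/z}$, which completes the induction.

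Now let $f$ be any point as in the statement, and suppose it is known modulo $\fm^N$. Choose $f^\circ\in\cL_X$ congruent to it. Then $f-f^\circ\equiv e^{t\kappa/z}\delta$ mod $\fm^{N+1}$, where $\delta$ has no pole, and
\begin{equation}\label{recursion}
\FT_B(e^{t\kappa/z}\delta)\equiv z\one+\pi^*\tau-[\FT_B(f^\circ)]_{\geqslant0}\mod\fm^{N+1}.
\end{equation}
Here $[-]_{\geqslant0}$ discards negative powers of $z$. By \eqref{order}, this determines $\delta$.
\end{proof}

\begin{definition}\label{theta}
Define $\theta_E\in\cA$ and $v_E\in\cA[[z]]$ by $f_E=zM^X_{\theta_E}v_E$, using Lemma \ref{giv}(2).
\end{definition}

Modulo $Q$ we have $\theta_E\equiv\tau+t\kappa$ and $v_E\equiv1$.

\begin{remark}\label{excomp}
In Section \ref{example}, the moduli space $\MM_{0,1}(\PP^1,1)=\PP^1$ has $\psi=-2y$ and $\ell=0$. It meets two strata, on which $\ell(\lambda)=\pm h+z/4$, and their classes restrict to functions of $h$ alone. Hence $\DD(z)=\zeta e^{(z-\psi)t/4}$. At $\tau=0$, the coefficient of $Q$ in $\theta_E$ is the value at $z=0$ of $\zeta(e^{(z-\psi)t/4}-1)/(z-\psi)$, as stated there. The formula for $\partial_y\theta_E$ follows from the divisor equation.
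\end{remark}

\section{Proof of main results}\label{s6}

\subsection{Construction of homomorphisms}
Fix $P$, and let $\theta\in\cA_K$ satisfy $\theta\equiv t\kappa$ mod $\fm$. By Proposition \ref{fourier}, $\FT_P(zM_\theta^X1)$ is a point of $\cL(\Omega^P)$ congruent to $z\one$ modulo $\fm$. Its tangent space is $T_\sigma$ for a unique $\sigma=\sigma(\theta)\in\fm\cH_X$. By Proposition \ref{geom}, $\star_\sigma$ is the big quantum product of $E/P$.

Proposition \ref{fourier} also holds over the dual numbers, so the linear map $\FT_P$ preserves tangent spaces. Hence there is a $K[[Q,\tau,z]]$-linear map $\Psi:\cA_K[[z]]\to\cH_X[[z]]$ with
\begin{equation}\label{Psi}
\FT_P(M_\theta^X\gamma)=M_\sigma\Psi(\gamma).
\end{equation}
Let $\Phi:\cA_K\to\cH_X$ be the differential of $\sigma$ at $\theta$.

\begin{lemma}\label{hom}
$\Phi$ is a ring homomorphism from $(\cA_K,\star_\theta)$ to $(\cH_X,\star_\sigma)$. Modulo $\fm$ it sends $\gamma\otimes u$ to $\gamma\otimes\Phi_0(u)$.
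\end{lemma}
\begin{proof}
Differentiate \eqref{Psi} with respect to $\theta$ along $\gamma'$, and multiply by $z$. Lemma \ref{giv}(1) gives
\begin{equation}\label{mult}
\Psi(\gamma'\star_\theta\gamma)\equiv\Phi(\gamma')\star_\sigma\Psi(\gamma)\mod z .
\end{equation}
Modulo $\fm$ we have $M_\theta^X=e^{t\kappa/z}$ and $M_\sigma=1$, so $\Psi(\gamma\otimes u)\equiv\gamma\otimes\hat u\one$. In particular $\Psi(1)$ is invertible. Both claims now follow from \eqref{mult}.
\end{proof}

For $\varphi\in\OO(J)\otimes K$, let $\varphi_\theta\in\cA_K$ be its pull-back to $\cY^*(\theta)$.

\begin{lemma}\label{key}
Let $a:=\Phi_0(\varphi|_{J_P})$. For every $\gamma\in\cA_K[[z]]$,
\[ M_\sigma^{-1}\FT_P(M_\theta^X\gamma,a)\in\Phi(\varphi_\theta)\star_\sigma\Psi(\gamma)+z\cH_X[[z]].\]
\end{lemma}
\begin{proof}
Expand $\varphi=\sum_mc^mu_{0,m}$ in $(A\otimes K)[[c]]$. By Proposition \ref{peterson}(3), this ring surjects onto $\cH_P$. By Lemma \ref{log}(1) and successive approximation in $z$, we can write
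\[ a=\sum_{n\geqslant0}\sum_mz^nc^m\,\hat u_{n,m}\one,\qquad u_{n,m}\in A\otimes K.\]
Put $\Delta_j:=z\partial_{t_j}+(\partial_{t_j}\theta)\star_\theta$, so that $z\partial_{t_j}\circ M_\theta^X=M_\theta^X\circ\Delta_j$. By \eqref{rules} and \eqref{Psi},
\[ \FT_P(M_\theta^X\gamma,a)=M_\sigma\Psi\Big(\sum_{n,m}z^nu_{n,m}\Delta^m\gamma\Big).\]
The sum converges because $\Delta_j\equiv\kappa_j$ is nilpotent modulo $(\fm,z)$. Modulo $z$ it equals $\varphi_\theta\star_\theta\gamma$. Now use \eqref{mult}.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
Apply Lemma \ref{key} with $\gamma=1$ to a function $\varphi$ that vanishes on $J_P$. It gives $\Phi(\varphi_\theta)=0$. By Proposition \ref{peterson}(3), $\Phi$ therefore factors through the quotient $\OO(\cY_P^*(\theta))$ of $\cA_K$.

Modulo $\fm$ we have $\partial_{t_j}\theta=\kappa_j$. Since the completion of $\OO(J)$ is $A[[c]]$, it follows that
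\[ \OO(\cY_P^*(\theta))/\fm=H(X)\otimes_{\CC[c]}\OO(J_P).\]
By Lemma \ref{hom}, the reduction of $\Phi$ is $\mathrm{id}\otimes\Phi_0$, which is bijective by Proposition \ref{peterson}. The target of $\Phi$ is free. By Nakayama's lemma, $\Phi$ is bijective modulo each $\fm^N$, and hence bijective.

Finally, $\sigma(\theta+\delta)\equiv\sigma(\theta)+\Phi(\delta)$ mod $\fm^{N+1}$ for $\delta\in\fm^N\cA_K$. Since $\Phi$ is surjective, successive approximation reaches every element of $\fm\cH_X$. \qed

\subsection{Proof of Theorem \ref{A}}
Take $\theta=\theta_E$. By \eqref{allP} and \eqref{Psi}, we have $zM_\sigma\Psi(v_E)=zM_{\pi^*\tau}\one$. The uniqueness in Lemma \ref{giv}(2) gives
\[ \sigma(\theta_E)=\pi^*\tau,\qquad\Psi(v_E)=\one\]
for every $P$. Theorem \ref{B} now gives the first isomorphism. Differentiating $\sigma(\theta_E)=\pi^*\tau$ in $\tau$ gives (1), and \eqref{recursion} gives (3).

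For $a\in H_G(G/P)$, let $\bar a$ be the pull-back of $\Phi_0^{-1}(a)\in\OO(\cY_P)$ to $\cY_P^*(\theta_E)$. Lemma \ref{key} with $\gamma=v_E$ gives
\begin{equation}\label{formula}
\Phi(\bar a)=M_{\pi^*\tau}^{-1}\,\FT_P(f_E/z,a)\big|_{z=0}.
\end{equation}
Modulo $Q$, the right side is $e^{-\tau/z}e^{\tau/z}a=a$.

Let $p\in H^2_G(G/P)$, and put $\nabla_p:=z\partial_p+p\,\bullet$. If $\epsilon^2=0$, then $(\Omega^P)^{\epsilon p}=\Omega^P+\epsilon\partial_p\Omega^P$ by Proposition \ref{geom}, and $M^\omega_{\epsilon p}=1+\epsilon z^{-1}p\,\bullet$. So Lemma \ref{ops}(1) says that $\nabla_p$ commutes with $\hat u$ for $u\in A$, and Lemma \ref{ops}(3) gives $\nabla_pM_{\pi^*\tau}\one=M_{\pi^*\tau}p$. Since $f_E$ does not involve $q$,
\[ \FT_P(f_E/z,p)=\FT_P(f_E/z,\nabla_p\one)=\nabla_pM_{\pi^*\tau}\one=M_{\pi^*\tau}p .\]
Hence $\Phi(\bar p)=p$, which proves (2).

It remains to identify the subalgebra $\OO(\cY_P(\theta_E))$. We claim that only effective monomials $Q^\beta q^d$ occur in \eqref{formula}. For $M_{\pi^*\tau}$, and hence for its inverse, this is clear from the definition of $\Omega^P$. By \eqref{triang}, $\hat D_\lambda a$ is a $\CC(h,z)$-linear combination of those $\Sh_\mu a$ for which $\fI_\lambda\subset\overline\fI_\mu$. If $q^d$ occurs in $\Sh_\mu a$, then $\fI_\mu$ lies over the image of $\fN_{1,d}$. That image is closed, so $\overline\fI_\lambda$ lies over it too. If moreover $\Xi^\lambda$ contributes to the $Q^\beta$-term of \eqref{fE}, then some stable map to $X$ of class $\beta$ lies in this image. It therefore lifts to a curve in $E/P$ of class $(\beta,d)$. This proves the claim.

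Together with (1), the claim shows that $\Phi$ maps $\OO(\cY_P(\theta_E))$ into $QH(E/P)$. Let $\gamma$ run over a basis of $H(X)$ and $a$ over a $\CC[c]$-basis of $H_G(G/P)$. The elements $\Phi(\partial_\gamma\theta_E\cdot\bar a)$ are congruent modulo $\fm\cap\Lambda_P$ to the Leray--Hirsch basis of $H(E/P)$. Since $\Lambda_P$ is complete, they form a $\Lambda_P$-basis of $QH(E/P)$. The restriction of $\Phi$ is thus surjective, and it is injective because $\Phi$ is. \qed

\begin{remark}\label{equiv}
Suppose a torus acts on $E\to X$. Use equivariant cohomology for $X$, and add the equivariant parameters to $\fm$. Modulo $\fm^N$, equivariant integrals are integrals over algebraic cycles in proper approximations of the Borel construction, so Proposition \ref{rigid} still applies. The remaining arguments are unchanged, and Theorems \ref{A} and \ref{B} hold equivariantly. If $X$ is a point and $T$ acts on $E=G$, then $\theta_E=\tau+\sum t_jc_j(h)$. In that case Theorem \ref{A} is the completion at $h=0$ of \cite[Theorems A and B]{Ch}, with complex coefficients.
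\end{remark}

\appendix
\section{Deferred proofs}\label{app}

\begin{lemma}[Used in Proposition \ref{rigid}]\label{alter}
For a family over a projective variety $S$, there are an alteration $S'\to S$ and an $S$-morphism $S'\to S_m$ such that the resulting $(n+m)$-pointed curve is stable and its bundle has a $B$-reduction.
\end{lemma}
\begin{proof}
Over the geometric generic point of $S$, the bundle $\cE/B$ has a section on each component of the curve. These sections can be joined by rational curves in the fibers, which gives a point of some $\fN_{n,d}$ for $P=B$. By properness, after an alteration there is a contraction $\cC'\to\cC$ on which the bundle has a $B$-reduction.

We stabilize $\cC'$ as in \cite[Section 4]{dJ}. \'Etale locally on $S$, there are disjoint sections of $\cC'$ that avoid the special points and meet each component of each fiber at least three times. After normalizing $S$ in a large Galois extension of its function field, such sections exist on the members of a finite Zariski cover. Their distinct generic points define a rational section of the space $S_m$ formed for $\cC'$. Replace $S$ by the closure of this section.

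We obtain a contraction $\cC''\to\cC'$ that is stable as a map. Each uncontracted component has three special points, so $\cC''$ is a stable curve. The composite $\cC''\to\cC$ gives the required morphism.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ops}]
We follow \cite[Section 2]{PPZ}. The dependence on $c$ causes no change, because $c_j(\cE)$ has the same value on both branches of a node and at all points of a contracted tree. In the second case put $\by=z(R\one'-\one)$. We use the following remark repeatedly.

$(*)$ A contracted tree with at most two special points, besides $m\geqslant1$ markings that carry multiples of $\psi$, contributes zero. Indeed, it moves in a space of dimension less than $m$.

\emph{Gluing.} For a glued family, $S_m$ is the reduced union of the loci given by the distributions of the $m$ markings between the two sides. So $\Omega^\rho$ and $\Omega^{\by}$ satisfy (T1) and (T2). Now restrict $R^*\Omega$ to a glued family. The trees in which the given node is an edge acquire the excess class $-\psi'-\psi''$, and the other trees contribute $\eta^{-1}$ at that node. The total is $(R(-\psi')\otimes R(-\psi''))\eta'^{-1}$, which proves (T2).

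\emph{Shift operators.} Localize on the space $S_m$ of $\PP^1_\lambda$. At a fixed point, the extra markings lie on trees attached at $0$ and $\infty$, with normal weights $z-\psi$ and $-z-\psi$. Hence
\[ \Omega^\rho(a,b)|_{\PP^1_\lambda}=\eta\big(\Sh_\lambda M_\rho^\omega(z)a,\,M_\rho^\omega(-z)b\big).\]
By $(*)$, $\Omega^{\by}=\Omega$ on $\PP^1_\lambda$. The curve is smooth, so $R^*\Omega(a,b)|_{\PP^1_\lambda}=\eta(\Sh_\lambda R(z)a,R(-z)b)$. In both cases the new shift operators are $U^{-1}\Sh_\lambda U$, and $\lambda=0$ gives (T4).

To pass to logarithms, use series whose terms are homogeneous elements of $K[h,z^{\pm1}]$, with degrees bounded below. The operators $U^{\pm1}$ act continuously on such series, because a term of $M_\rho^\omega$ with $m$ insertions has a pole of order at most $m$. The series for $\log\Sh_{o\lambda}$ converges on each element. So the operators $\hat u$ are conjugated by $U$ as well.

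\emph{The unit.} The map $S_{m+1}\to S_1\times_SS_m$ is birational for $S=\fB_n$, which gives (T3) for $\Omega^\rho$. The identity $(S_m)_{m'}=S_{m+m'}$ gives the composition law. For a series $\varphi$ and the divisor $D_i$ where the new marking meets the $i$-th one, we have
\begin{equation}\label{psi}
\fg_1^*\varphi(\psi_i)=\varphi(\psi_i)+D_i\cdot\fg_1^*\frac{\varphi(0)-\varphi(\psi_i)}{\psi_i},\qquad D_iD_j=0\quad(i\neq j).
\end{equation}
Applied to the extra markings, together with $(*)$, this gives
\[ \Omega^{\by}(\vec a,R(-\psi)\one')=\fg_1^*\Omega^{\by}(\vec a).\]
In particular, a trivalent vertex carrying the new leg acts as $\eta$. Now apply \eqref{psi} to the legs and edges in $\fg_1^*R^*\Omega(\vec a)$. The correction terms are the contributions to $R^*\Omega(\vec a,\one')$ of the trees with such a trivalent vertex, by the identities
\[ V(s,0)R(0)=\frac{R(0)-R(-s)}s,\]
\[ V(s,0)V(0,s')=\frac{V(0,s')-V(s,s')}s+\frac{V(s,0)-V(s,s')}{s'}.\]
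This proves (T3) for $R^*\Omega$.

\emph{Cones.} In a correlator defining $M^\Omega_{\rho+\sigma}$, forget the insertions $\rho$. Write $\psi=\bar\psi+D$ at the first marking, where $\bar\psi$ is the pulled-back class and $D$ is the locus where this marking lies on a contracted tree. Then
\[ \frac1{z-\psi}=\frac1{z-\bar\psi}+\frac D{(z-\psi)(z-\bar\psi)},\]
and (T2) gives $M^\Omega_{\rho+\sigma}=M_\rho^\omega M_\sigma^{\Omega^\rho}$, as in \cite{KM}. By Lemma \ref{giv}(2), this proves (2) in the first case.

In the second case, $(*)$ shows that the correlators of $\Omega^{\by}$ are the derivatives at $\by$ of the potential of $\Omega$. The potential of $R^*\Omega$ is the sum over trees formed from these vertices, the legs $R$ and the edges $V$. This is the genus-zero part of Givental's formula \cite[Proposition 7.3]{G1}, so it generates the Lagrangian $R^{-1}\cL(\Omega)$. The identity extends from formal points as in Lemma \ref{giv}. The same arguments apply to $\omega$.
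\end{proof}

\end{document}
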